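\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{prob}{Problem}

\def\zz{\mathbb{Z}}
\def\qq{\mathbb{Q}}
\def\ff{\mathbb{F}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\nr{{\rm nr}}
\def\Det{{\rm Det}}
\def\TT{\widetilde{T}}
\def\OO{\widetilde{O}}
\def\II{\widetilde{I}}
\def\qi{\mathbf{i}}
\def\qj{\mathbf{j}}
\def\qk{\mathbf{k}}
\def\wh{\widehat}

\begin{document}

\title{Cancellation in Integral Group Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
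\maketitle

\begin{abstract}
A finite group $G$ has projective cancellation (PC) if stably isomorphic finitely generated projective $\zz[G]$-modules are isomorphic, and it has stably free cancellation (SFC) if all finitely generated stably free $\zz[G]$-modules are free. By Jacobinski's theorem, only the totally definite quaternion components of $\qq[G]$ can obstruct these properties. Work of Swan, Chen, Bley, Hofmann, Johnston and Nicholson settles the groups of order at most $383$ (for SFC) and the groups without binary tetrahedral, octahedral or icosahedral quotients. In this article we classify all finite groups with either property, and we prove that the two properties are equivalent. The deciding condition is an analogue, for the definite components, of the nilpotent decomposition property.\\

Keywords: integral group ring, projective module, stably free module, cancellation, Wedderburn component, binary polyhedral group, nilpotent decomposition.
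\end{abstract}

\section{Introduction}

Let $G$ be a finite group. All modules will be finitely generated. We say that $\zz[G]$, or simply $G$, has {\it projective cancellation} (PC) if $X\oplus\zz[G]\simeq Y\oplus\zz[G]$ implies $X\simeq Y$ for all projective modules $X$ and $Y$. It has {\it stably free cancellation} (SFC) if every stably free module is free. Thus PC implies SFC. For arbitrary orders the converse is false \cite{SV}. The cancellation problem asks which finite groups have these properties.

We call a Wedderburn component of $\qq[G]$ {\it definite} if it is a totally definite quaternion algebra. The image of $G$ in such a component is a binary polyhedral group. So it is either a generalized quaternion group $Q_{4n}$, $n\geq2$, or one of the {\it exceptional} groups $\TT$, $\OO$, $\II$ of orders $24$, $48$, $120$. Jacobinski \cite{Jac} proved that $G$ has PC if there are no definite components. Swan \cite{Swa} showed that, among the binary polyhedral groups, each of PC and SFC holds exactly for
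\begin{equation}\label{seven}
Q_8,\quad Q_{12},\quad Q_{16},\quad Q_{20},\quad \TT,\quad \OO,\quad \II .
\end{equation}
Bley, Hofmann and Johnston \cite{BHJ} decided SFC for all groups of order at most $383$, with the help of a computer. Nicholson \cite{Nic1,Nic2} proved theorems that lift cancellation from a quotient to the whole group. Combining them with results of Swan, Chen and \cite{BHJ}, he solved the problem for groups without exceptional quotients and for some further families. For groups with exceptional quotients the classification has remained incomplete.

The aim of this article is to complete it. Our criterion resembles the nilpotent decomposition property, which is studied by Jespers and Sun \cite{JS} and goes back to \cite{HPW}. That property asks that $\alpha e\in\zz[G]$ for each nilpotent $\alpha\in\zz[G]$ and each central idempotent $e$ of $\qq[G]$. It is automatic when there is only one matrix component. When there are several, Jespers and Sun test it, type by type, against the congruences that link the components. Our criterion concerns the definite components. These contain no nonzero nilpotent elements, and the criterion involves elements that are nilpotent modulo $2$ instead. Theorem~\ref{thmA} states that PC and SFC are both equivalent to the resulting decomposition property, together with a known restriction on the quaternion quotients. Theorem~\ref{thmB} turns this into an explicit classification. It follows that there are infinitely many minimal groups without cancellation that have no quaternion quotient.

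Section~\ref{secPre} collects the known results that we need and describes the orders spanned by the groups in \eqref{seven}. In Section~\ref{secDP} we introduce the decomposition property and show that it yields cancellation. Here we use Fr\"ohlich's id\`elic description of projective modules \cite{Fro}; reducing cancellation to a question on double cosets is also the method of \cite{Swa}. Section~\ref{secExc} treats the three exceptional types in turn and ends with the main results. For the octahedral type we need the integral logarithm of Oliver and Taylor.

\section{Preliminaries}\label{secPre}

For an order $\Gamma$ in a semisimple $\qq$-algebra $A$ we put $\Gamma_p=\Gamma\otimes\zz_p$, $\wh\Gamma=\prod_p\Gamma_p$ and $\wh A=\wh\Gamma\otimes\qq$. The reduced norm is denoted by $\nr$, and a superscript $1$ indicates the group of elements of reduced norm one. We will often use that units and idempotents lift along surjections of $\zz_p$-orders.

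Let $\cE$ be the set of primitive central idempotents $e$ such that $A_e=\qq[G]e$ is definite. For $e\in\cE$ we write $G_e=Ge$ and $\Lambda_e=\zz[G]e$, and $N_e$ is the kernel of $G\to G_e$. A binary polyhedral group has exactly one faithful definite component. Hence $e\mapsto N_e$ is a bijection from $\cE$ onto the set of normal subgroups with binary polyhedral quotient. We call $e$ {\it exceptional} if $G_e$ is. Finally we put
$$f=\sum_{e\in\cE}e\qquad\text{and}\qquad\Lambda=\zz[G]f\subseteq\prod_{e\in\cE}\Lambda_e .$$

The following condition will be used throughout.
\begin{enumerate}
\item[(Q)] There is at most one $N\trianglelefteq G$ such that $G/N$ is a generalized quaternion group $Q_{4n}$, $n\geq 2$, and for this subgroup $n\leq5$.
\end{enumerate}

\begin{thm}[\cite{Swa,BHJ,Nic2}]\label{thmKnown}
\textup{(i)} \textup{SFC} is inherited by quotient groups.

\textup{(ii)} A finite group with \textup{SFC} and without exceptional quotients satisfies \textup{(Q)}.
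\end{thm}

Part (ii) rests on the failure of SFC for $Q_{4n}$ with $n\geq6$, for $Q_{4n}\times C_2$ with $2\leq n\leq5$, and for four groups of orders $32$, $36$, $64$ and $100$. This is the only place where we depend on machine computations.

\begin{cor}\label{corQ}
Every finite group with \textup{SFC} satisfies \textup{(Q)}.
\end{cor}

\begin{proof}
All quaternion quotients of $G$ factor through $G/G''$. This group has SFC, and it has no exceptional quotient because $\TT$, $\OO$ and $\II$ are not metabelian.
\end{proof}

We next fix some local notation. Let $O$ be the ring of integers of a $p$-adic field, with maximal ideal $\mathfrak m$ and residue field $k$. Let $\cO$ be either the unramified quadratic extension of $O$ or $O\times O$, with its involution $a\mapsto\bar a$. Put
$$H=\cO\oplus\cO\pi,\qquad \pi a=\bar a\pi,\qquad \pi^2\text{ a generator of }\mathfrak m .$$
In the first ({\it division}) case $H$ is the maximal order of the quaternion division algebra. In the second ({\it split}) case it is the ring of matrices in $M_2(O)$ that are upper triangular modulo $\mathfrak m$. For $n\geq1$ let $U_n=1+\pi^nH$ and $S_n=U_n\cap H^1$. By $[X,Y]$ we mean the closed subgroup generated by the commutators. Computations of the following kind go back to Riehm \cite{Rie}.

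\begin{lem}\label{lemComm}
\textup{(i)} $[U_1,U_1]\supseteq S_2$.

\textup{(ii)} Assume that we are in the division case or that $|k|>2$. If $n$ is odd, then $[H^\times,U_n]\supseteq S_n$ and $S_n$ maps onto $U_n/U_{n+1}$.

\textup{(iii)} $[\GL_2(O),1+\mathfrak mM_2(O)]$ contains the kernel of $\SL_2(O)\to\SL_2(k)$.
\end{lem}

\begin{proof}
It suffices to fill each layer of the filtration with commutators. Identify $U_l/U_{l+1}$ with $\cO/\mathfrak m\cO$ through $1+c\pi^l\mapsto c$.

Let $l$ be even. The image of $S_l$ consists of elements of trace zero, that is, of elements $a-\bar a$. Such an element is the image of the commutator of $1+a\pi$ and $1+\pi^{l-1}$.

Let $l$ be odd. For $l\geq3$, the commutator of $1+a\pi$ and $1+b\pi^{l-1}$ has image $a(\bar b-b)$, and $b$ can be chosen with $\bar b-b$ a unit. This proves (i). Under the assumption in (ii) there is $t\in\cO^\times$ with $t/\bar t-1$ a unit. The commutator of $t$ and $1+a\pi^l$ has image $(t/\bar t-1)a$, and (ii) follows.

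For (iii), note that the matrices $gXg^{-1}-X$, with $g\in\GL_2(k)$ and $X\in M_2(k)$, span the matrices of trace zero.
\end{proof}

\begin{lem}\label{lemOrders}
Let $G_e$ be one of the groups in \eqref{seven}.
\begin{enumerate}
\item[(i)] The center $O_e$ of $\Lambda_e$ is the ring of integers of $\qq$, $\qq(\sqrt2)$ or $\qq(\sqrt5)$. Its totally positive units are squares.
\item[(ii)] $\wh A_e^\times=A_e^\times\wh\Lambda_e^\times$, $\;\wh A_e^1=A_e^1\wh\Lambda_e^1$ and $\Lambda_e^1=G_e$.
\item[(iii)] $\Lambda_{e,p}\simeq M_2(O_e\otimes\zz_p)$, except in the following cases.
$$\begin{array}{|c|c|c|c|c|c|}\hline
G_e&Q_8&Q_{16}&Q_{12}&Q_{20}&\TT\\ \hline
p&2&2&3&5&2\\ \hline
\Lambda_{e,p}&O+\pi H&O+\pi H&H&H&H\\ \hline
\text{case}&\text{division}&\text{split}&\text{division}&\text{split}&\text{division}\\ \hline
\end{array}$$
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is clear, since $1+\sqrt2$ and $(1+\sqrt5)/2$ have norm $-1$. The groups $Q_{12}$, $\TT$, $\OO$, $\II$ span the classical maximal orders of reduced discriminant $3$, $2$, $1$, $1$. These have class number one, and their groups of units of norm one are the given groups \cite[Chapter~V]{Vig}. This gives (iii) and the first and last claims of (ii) for these four groups.

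The groups $Q_8$, $Q_{16}$, $Q_{20}$ lie in $\TT$, $\OO$, $\II$ respectively; let $\mathcal M$ be the corresponding maximal order. The order spanned by $Q_{4n}$ has reduced discriminant $(\xi_{2n}-\xi_{2n}^{-1})^2$, where $\xi_{2n}$ is a primitive $2n$-th root of unity. So $[\mathcal M:\Lambda_e]=2,4,5$. Reduce $\mathcal M$ modulo its maximal ideal above $2$, $2$, $5$, obtaining $\ff_4$, $M_2(\ff_2)$, $M_2(\ff_5)$. In a suitable basis, $\Lambda_e$ maps into $\ff_2$, into $\ff_2+\ff_2E_{12}$, and into the upper triangular matrices. These subrings have index $2$, $4$, $5$, so $\Lambda_e$ is their full preimage. This proves (iii). Moreover, $\wh{\mathcal M}^\times/\wh\Lambda_e^\times$ is $\ff_4^\times$, $\mathbb P^1(\ff_2)$, $\mathbb P^1(\ff_5)$. The group $\mathcal M^1$ acts transitively on this set, with stabilizer $G_e$. Hence $\wh A_e^\times=A_e^\times\wh\Lambda_e^\times$ and $\Lambda_e^1=G_e$.

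Finally, write $s\in\wh A_e^1$ as $au$ with $a\in A_e^\times$ and $u\in\wh\Lambda_e^\times$. Then $\nr(a)$ is a totally positive unit, say $z^2$, and $s=(az^{-1})(zu)\in A_e^1\wh\Lambda_e^1$.
\end{proof}

\section{The Decomposition Property and Cancellation}\label{secDP}

We realize $\TT$ as the unit group of the Hurwitz order, with $Q_8=\{\pm1,\pm\qi,\pm\qj,\pm\qk\}$. For exceptional $e$ we define a two-sided ideal of $\Lambda_e$ by
$$J_e=2(1+\qi)\Lambda_e,\qquad J_e=\sqrt2\,\Lambda_e,\qquad J_e=2\Lambda_e,$$
according as $G_e$ is $\TT$, $\OO$ or $\II$. Its $2$-adic completion is the cube of the Jacobson radical of $\Lambda_{e,2}$ in the first case, and the radical itself in the other two.

\begin{defn}
The group $G$ has the {\it definite decomposition property} (DD) if $J_e\subseteq\Lambda$ for every exceptional $e$. In other words, if $\alpha\in\Lambda$ and $\alpha e\in J_e$, then $\alpha e\in\Lambda$.
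\end{defn}

\begin{exmp}
If $\qq[G]$ has only one definite component, then DD holds trivially. The group $\II\times\langle z\rangle$, with $z$ of order $2$, has two definite components. It also has DD, since $1+z$ and $1-z$ have components $(2,0)$ and $(0,2)$.
\end{exmp}

We first locate the congruences between the components. Let $O_p(X)$ denote the largest normal $p$-subgroup of a group $X$. For $M\trianglelefteq G$, let $f_M$ be the sum of those $e\in\cE$ for which $M$ is the preimage of $O_2(G_e)$.

\begin{lem}\label{lemLink}
If $p$ is odd and $e$ is exceptional, then $e\in\Lambda_p$. Moreover, $f_M\in\Lambda_2$ for every $M\trianglelefteq G$.
\end{lem}

\begin{proof}
An element $g\in G_e$ of prime order $\ell$ satisfies $1+g+\cdots+g^{\ell-1}=0$, because $A_e$ is a division ring. So if $\ell\neq p$, it acts nontrivially on every simple $\Lambda_{e,p}$-module. Hence the kernel of $G_e$ on such a module is exactly $O_p(G_e)$.

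For odd $p$, the group $G_e/O_p(G_e)$ is exceptional only when $e$ is exceptional, and then $O_p(G_e)=1$. Therefore, if $e'$ is either of the idempotents in the statement, the rings $\Lambda_pe'$ and $\Lambda_p(f-e')$ have no simple $G$-module in common. Now $\Lambda_p$ is their fibre product over a common quotient ring. This ring must be zero, so $e'\in\Lambda_p$.
\end{proof}

Thus DD can be checked in the $2$-adic orders $\Lambda_2f_M$. {\it For the rest of this section we assume \textup{(Q)}}, so that Lemma~\ref{lemOrders} applies to every $e\in\cE$. Put
$$S=\prod_{e\in\cE}\wh\Lambda_e^1,\qquad W=\prod_{e\in\cE}G_e,\qquad
\cU=\{u\in\wh\zz[G]^\times\mid\nr(u)\in\nr(\qq[G]^\times)\}.$$
For $u\in\cU$, each $\nr(ue)$ is a totally positive unit of $O_e$. Hence there is $z\in\prod_eO_e^\times$ with $z^2=\nr(uf)$. Let $P$ be the set of all elements $z^{-1}uf$ obtained in this way. It is a subgroup of $S$.

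\begin{prop}\label{propCrit}
The group $G$ has \textup{SFC} if and only if $S=WP$. It has \textup{PC} if and only if $S=W\cdot xPx^{-1}$ for all $x\in\prod_e\wh\Lambda_e^\times$.
\end{prop}

\begin{proof}
Write $\Gamma=\zz[G]$ and $A=\qq[G]$. We recall the following facts from \cite{Fro} and \cite[\S\S49, 51]{CR}. Projective $\Gamma$-modules are locally free, and cancellation holds in rank at least two. The modules of rank one are classified by $A^\times\backslash\wh A^\times/\wh\Gamma^\times$. The modules given by $x$ and $y$ are stably isomorphic if and only if $\nr(yx^{-1})\in\nr(A^\times)\nr(\wh\Gamma^\times)$. Consequently, the module given by $x$ is the only one in its stable class if and only if
\begin{equation}\label{star}
sx\in A^\times x\,\wh\Gamma^\times\quad\text{for all }s\in\wh A^1 .
\end{equation}
By Lemma~\ref{lemOrders}(ii) we may assume that $xf\in\prod_e\wh\Lambda_e^\times$. We show that \eqref{star} is then equivalent to $S=W\cdot xPx^{-1}$. The free module corresponds to $x=1$.

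Assume \eqref{star}. Let $s\in S$, extended by $1$ in the remaining components, and write $s=axux^{-1}$ with $a\in A^\times$ and $u\in\wh\Gamma^\times$. Then $u\in\cU$ and $sf=(zaf)\cdot x(z^{-1}uf)x^{-1}$, with $z$ as above. The first factor is a rational element of $S$, so it lies in $W$ by Lemma~\ref{lemOrders}(ii).

Conversely, assume $S=W\cdot xPx^{-1}$ and let $s\in\wh A^1$. After multiplying $s$ on the left by an element of $A^1$, we have $sf\in S$. Write $sf=w\cdot x(z^{-1}uf)x^{-1}$ with $w\in W$ and $u\in\cU$. Choose $a\in A^\times$ with $af=wz^{-1}$ and $\nr(a)=\nr(u)^{-1}$. Then $t=a^{-1}sxu^{-1}x^{-1}$ lies in $\wh A^1$ and $tf=f$. The algebra $A(1-f)$ has no definite component, so its norm one group has strong approximation. Thus $t=bxvx^{-1}$ with $b\in A^1$ and $v\in\wh\Gamma^1$. It follows that $sx=ab\,x\,vu$.
\end{proof}

\begin{prop}\label{propSuff}
If $G$ satisfies \textup{(Q)} and has \textup{DD}, then $G$ has \textup{PC}.
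\end{prop}

\begin{proof}
Let $P_1\subseteq P$ be the image of $\wh\zz[G]^1$. This is a closed normal subgroup of $\wh\Lambda^\times$, and it is the product of its $p$-adic components. It contains all commutators of $\wh\Lambda^\times$. It also contains the elements $1+\epsilon y(1-\epsilon)$, where $\epsilon,y\in\Lambda_p$ and $\epsilon$ is idempotent, because they lift to unipotent units of $\zz_p[G]$.

For exceptional $e$, let $K_e$ consist of the elements of $\wh\Lambda_e^1$ whose $2$-adic component is congruent to $1$ modulo $J_e$. This is a normal subgroup of $\wh\Lambda_e^\times$. We claim that
\begin{equation}\label{eqK}
\wh\Lambda_e^1=G_eK_e\qquad\text{and}\qquad K_e\subseteq P_1 .
\end{equation}
The first statement holds for $\OO$ and $\II$ because they map onto $\SL_2(\ff_2)$ and $\SL_2(\ff_4)$. For $\TT$, the group $H^1/S_3$ has order at most $3\cdot4\cdot2$, and $\TT$ embeds in it since $-1\notin S_3$.

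We check the second statement prime by prime. For odd $p$, the ring $\Lambda_{e,p}=M_2(O_e\otimes\zz_p)$ is a direct factor of $\Lambda_p$ by Lemma~\ref{lemLink}, and its norm one group is generated by elementary matrices. Let $p=2$. By DD, each $y\in1+J_{e,2}$, extended by $1$ in the other components, is a unit of $\Lambda_2$. Its commutators with $\Lambda_2^\times$ are again $1$ outside the component $e$. Hence $P_1$ contains $[\Lambda_{e,2}^\times,1+J_{e,2}]$. By Lemma~\ref{lemComm}(ii) and (iii), this group contains the $2$-adic part of $K_e$. So \eqref{eqK} holds.

Suppose now that there is a non-exceptional $e_0\in\cE$. We claim that
\begin{equation}\label{eqQ}
\wh\Lambda_{e_0}^1=G_{e_0}\cdot P_1e_0 .
\end{equation}
At the primes where $\Lambda_{e_0,p}$ is a matrix ring, $P_1e_0$ contains the elementary matrices. So only the prime in Lemma~\ref{lemOrders}(iii) has to be considered. For $Q_{12}$ and $Q_{20}$, the group $P_1e_0$ contains $S_1$ by Lemma~\ref{lemComm}(ii). The quotient $H^1/S_1$ is cyclic of order $4$, and it is generated by any element of $G_{e_0}$ with square $-1$. For $Q_8$ and $Q_{16}$ we have $\Lambda_{e_0,2}^\times=U_1$, and $P_1e_0$ contains $S_2$ by Lemma~\ref{lemComm}(i). Since $G_{e_0}$ spans $O+\pi H$, the elements $g-1$ span $\pi H/\pi^2H$. Thus $G_{e_0}$ maps onto $U_1/U_2$, and \eqref{eqQ} follows.

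Let $x\in\prod_e\wh\Lambda_e^\times$ and $s\in S$. As $P_1e_0$ is normal in $\wh\Lambda_{e_0}^\times$, there is $y\in xP_1x^{-1}$ with $sy^{-1}e_0\in G_{e_0}$. (If there is no $e_0$, take $y=1$.) By \eqref{eqK}, $sy^{-1}\in W\prod_eK_e$ and $\prod_eK_e\subseteq xP_1x^{-1}$. Hence $s\in W\cdot xPx^{-1}$, and Proposition~\ref{propCrit} applies.
\end{proof}

\section{Cancellation for Groups with Exceptional Quotients}\label{secExc}

For each exceptional type we state a condition on $G$. We prove that it follows from SFC, and that it implies $J_e\subseteq\Lambda$ for the components of that type. Whenever SFC is assumed, Corollary~\ref{corQ} and Proposition~\ref{propCrit} give $S=WP$. We then project this equality to the prime $2$ and to some of the components.

\subsection{Binary tetrahedral quotients}

Let $\omega=(-1+\qi+\qj+\qk)/2\in\TT$, an element of order $3$. Define $\beta:Q_8\to\zz[\omega]$ by
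$$\beta(\pm1)=0,\qquad\beta(\pm\qi)=\pm1,\qquad\beta(\pm\qj)=\pm\omega,\qquad\beta(\pm\qk)=\pm\omega^2 .$$
Let $M\trianglelefteq G$ have index $3$, and let $N_1,\ldots,N_r$ be the normal subgroups of $G$ with $N_i\leq M$ and $G/N_i\simeq\TT$. Fix $h\in G\setminus M$ of $3$-power order. The automorphism group of $\TT$ is transitive on the elements of order $3$. So we can choose epimorphisms $\rho_i:G\to\TT$ with kernel $N_i$ and $\rho_i(h)=\omega$. Then $\rho_i(M)=Q_8$. The condition is that, for every such $M$:
\begin{enumerate}
\item[(T)] if $c_1,\ldots,c_r\in\zz[\omega]$ and $\sum_ic_i\beta(\rho_i(g))\equiv0\pmod4$ for all $g\in M$, then every $c_i$ is divisible by $2$.
\end{enumerate}
The proof below shows that this does not depend on the choices made.

\begin{lem}\label{lemT}
If $G$ has \textup{SFC}, then \textup{(T)} holds. If \textup{(T)} holds, then $J_e\subseteq\Lambda$ whenever $G_e\simeq\TT$.
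\end{lem}

\begin{proof}
The $2$-adic Hurwitz order is $H=\cO\oplus\cO\pi$, with $\cO=\zz_2[\omega]$ and $\pi=\qi-\qj$. Write $y=a(y)+b(y)\pi$ for $y\in H$ or $y\in H^r$. Conjugation by $\omega$ fixes $a(y)$ and multiplies $b(y)$ by $\omega^2$, and it maps $\qi\mapsto\qk\mapsto\qj$. Hence $b=b(\qi)\beta$ on $Q_8$. Here $b(\qi)$ is a unit, since $b(\qi)\pi=(2\qi-\qj-\qk)/3$ has norm $2/3$.

The $\rho_i$ identify $\Gamma=\Lambda_2f_M$ with a subring of $H^r$ that contains $\cO$ diagonally. As $1-\omega^2$ is a unit, $y\in\Gamma$ implies $b(y)\pi\in\Gamma$. The $\cO$-module $L=b(\Gamma)$ is spanned by the vectors $(\beta(\rho_i(g)))_i$ with $g\in M$. By duality in $(\cO/4\cO)^r$, condition (T) says that $L+4\cO^r\supseteq2\cO^r$. By Nakayama's lemma this means that $L\supseteq2\cO^r$. Since $\Gamma$ projects onto each factor $H$, this is equivalent to $(2\pi H)^r\subseteq\Gamma$. With Lemma~\ref{lemLink}, the second statement follows.

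Now assume SFC. We first show that $\Gamma^\times$ and $G$ have the same image in $(H/2H)^r$. For $g\in G$, all coordinates of $a(g)$ are congruent modulo $2$, and for $g\in M$ we have $g\equiv1+b(g)\pi$. So the classes of $b(g)$, $g\in M$, form an additive group. It is stable under multiplication by $\omega^2$, hence it is the image of $L$. Every unit of $\Gamma$ is therefore congruent to some $h^mg$ with $g\in M$, as claimed.

Let $s\in S_3^r$. Since $S=WP$, and since the signs $z$ can be absorbed in $W$, there is $w\in\TT^r$ with $ws\in\Gamma^\times$. Then $w\equiv ws\equiv g\pmod{2}$ for some $g\in G$. The kernel of $\TT\to(H/2H)^\times$ is $\{\pm1\}$, so $w=\eta g$ with $\eta\in\{\pm1\}^r$. Thus $\eta s\in\Gamma$ and $\eta b(s)\in L$. As $b(s)\in2\cO^r$, we get $b(s)\in L+4\cO^r$. By Lemma~\ref{lemComm}(ii), $b(s)$ runs through all classes of $2\cO^r/4\cO^r$. This proves (T).
\end{proof}

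\subsection{Binary octahedral quotients}

In this subsection $\Sigma_n$ denotes the symmetric group of degree $n$. Let $M\trianglelefteq G$ with $G/M\simeq\Sigma_3$. Let $N_1,\ldots,N_r$ be the normal subgroups of $G$ with $N_i\leq M$ and $G/N_i\simeq\OO$, and let $e_1,\ldots,e_r$ be the corresponding idempotents. Write $Z_i/N_i$ for the center of $G/N_i$. Then $G/Z_i\simeq\Sigma_4$ and $|M/Z_i|=4$. The condition is that, for every such $M$:
\begin{enumerate}
\item[(O)] the natural map $M\to\prod_{i=1}^rM/Z_i$ is surjective.
\end{enumerate}

Each $M/Z_i$ is a copy of the absolutely simple two-dimensional $\ff_2[\Sigma_3]$-module $V$. Hence the image of $M$ is $V\otimes C$ for a subspace $C\subseteq\ff_2^r$, and (O) says that $C=\ff_2^r$.

Let $\chi_i(g)\in\zz[\sqrt2]$ be the reduced trace of $ge_i$. It is $0$ or $\pm2$ if $g\in M$, and it is $\pm1$ if $gM$ has order $3$. Suppose that $\tau=gM$ has order $2$; we then call $g$ {\it odd}. Define $c(g)\in\ff_2^r$ by $c(g)_i=1$ if $gZ_i$ is a $4$-cycle and $c(g)_i=0$ otherwise. Then $\chi_i(g)=\pm\sqrt2$ in the first case and $\chi_i(g)=0$ in the second. The image of $g^2$ in $V\otimes C$ is $v_\tau\otimes c(g)$, where $v_\tau$ is the nonzero vector fixed by $\tau$. Therefore
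\begin{equation}\label{eqc}
c(g)\in C\quad\text{for all odd }g.
\end{equation}

We need a congruence for global reduced norms. Put $\varepsilon=1+\sqrt2$.

\begin{lem}\label{lemLog}
Assume \textup{(Q)}. Let $u\in\cU$ and write $\nr(ue_i)=\varepsilon^{2k_i}$. Then $(k_1,\ldots,k_r)$, read modulo $2$, lies in $C$.
\end{lem}

\begin{proof}
Let $u_2\in\zz_2[G]^\times$ be the $2$-adic component of $u$. Define a linear form $\lambda$ on the $\overline\qq_2$-valued class functions of $G$ by $\lambda(\chi)=\log\Det_\chi(u_2)$ for irreducible $\chi$, where $\log$ is the $2$-adic logarithm. For a class function $\phi$ put $(\psi\phi)(g)=\phi(g^2)$. The integrality theorem of Oliver and Taylor \cite[Theorem~6.2]{Oli} states that there are $b_g\in\zz_2$ with
$$\lambda(\phi)-\tfrac12\lambda(\psi\phi)=\sum_{g\in G}b_g\phi(g)\quad\text{for all class functions }\phi .$$
The functions that are constant on rational classes are spanned by the sums of Galois orbits of irreducible characters, and they are preserved by $\psi$. For such a sum, $\Det(u_2)$ is the norm of a global unit, because $u\in\cU$. So it is $\pm1$, and $\lambda$ vanishes on all these functions. It follows that
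\begin{equation}\label{eqb}
\sum_{g\in K}b_g=0\quad\text{for every rational class }K\text{ of }G .
\end{equation}

Let $X\subseteq\{1,\ldots,r\}$ be the support of a vector orthogonal to $C$. We must show that $\kappa=\sum_{i\in X}k_i$ is even. Put $\theta=\sum_{i\in X}(\chi_i-\chi_i')$, where $\chi_i'$ is the Galois conjugate of $\chi_i$. This function is supported on odd elements, so $\psi\theta=0$. By \eqref{eqc}, each value of $\theta$ is a sum of an even number of terms $\pm2\sqrt2$, and so lies in $4\sqrt2\,\zz$. Moreover, $\theta$ is constant up to sign on each rational class. Hence \eqref{eqb} gives
$$4\kappa\log\varepsilon=\lambda(\theta)=\sum_gb_g\theta(g)\in8\sqrt2\,\zz_2 .$$
Normalize the valuation by $v(2)=1$. Since $-\varepsilon^2=1-(4+2\sqrt2)$ and $v(4+2\sqrt2)=3/2>1$, we have $v(\log\varepsilon)=1/2$. Thus $\kappa$ is even.
\end{proof}

\begin{lem}\label{lemO}
If $G$ has \textup{SFC}, then \textup{(O)} holds. If \textup{(O)} holds, then $J_e\subseteq\Lambda$ whenever $G_e\simeq\OO$.
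\end{lem}

\begin{proof}
Assume (O) and let $g$ be odd. Replacing $g$ by $gm$, with $m\in M$, changes the image of $g^2$ by $(1+\tau)m$. Since $(1+\tau)V=\{0,v_\tau\}$, we can choose $g$ such that $c(g)$ is the $i$-th basis vector. Any summand $e$ of $f_M$ other than $e_1,\ldots,e_r$ has $G_e=Q_{4n}$, with $g$ outside the cyclic subgroup of order $2n$, so that $ge$ has trace $0$. Therefore $(g+g^{-1})f_M=\pm\sqrt2\,e_i$. By Lemma~\ref{lemLink}, $J_{e_i}\subseteq\Lambda$.

Now assume SFC. Let $O=\zz_2[\sqrt2]$, and let $\Gamma$ be the image of $\zz_2[G]$ in $\prod_i\Lambda_{e_i,2}\simeq M_2(O)^r$. The only simple $\Gamma$-module is $V$. Lifting matrix units, we may write $\Gamma=M_2(R)$ for a subring $R$ of $O^r$. Taking traces shows that $R$ is spanned by the vectors $(\chi_i(g))_i$. So by \eqref{eqc} its image in $(O/2O)^r$ is contained in the ring $\overline R=\ff_2+\sqrt2\,C$.

The group $\SL_2(O/2O)$ has order $48$. The image of $G_{e_i}$ in it is $\Sigma_4$, because $(g-1)/2$ is not integral when $g$ has order $4$. Let $\delta_i:\SL_2(O/2O)\to\ff_2$ be the homomorphism whose kernel is this image. The scalar matrix $\varepsilon$ is a nontrivial central element of $\SL_2(O/2O)$, so $\delta_i(\varepsilon)=1$. Together the $\delta_i$ define an epimorphism $\delta:S\to\ff_2^r$ that vanishes on $W$.

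We claim that $\delta(\SL_2(\overline R))\subseteq C$. As $G$ maps onto $\SL_2(\ff_2)$, it is enough to consider the kernel of reduction modulo $\sqrt2$, which is $1+\sqrt2\,(\mathfrak{sl}_2(\ff_2)\otimes C)$. Each $\delta_i$ induces a nonzero invariant linear form on $\mathfrak{sl}_2(\ff_2)\simeq\ff_2\oplus V$. There is only one such form, and the claim follows.

Consider an element $z^{-1}uf$ of $P$, where $ze_i=\pm\varepsilon^{k_i}$. Since $\varepsilon^2\equiv1\pmod2$, the image of $u$ lies in $\SL_2(\overline R)$. Hence $\delta(z^{-1}uf)\in(k_1,\ldots,k_r)+C$, and this coset is $C$ by Lemma~\ref{lemLog}. We conclude that $\ff_2^r=\delta(WP)\subseteq C$.
\end{proof}

\subsection{Binary icosahedral quotients}

Here the condition is:
\begin{enumerate}
\item[(I)] $G$ has no quotient isomorphic to $\II\times C_2\times C_2$.
\end{enumerate}

\begin{lem}\label{lemI}
If $G$ has \textup{SFC}, then \textup{(I)} holds. If \textup{(I)} holds, then $J_e\subseteq\Lambda$ whenever $G_e\simeq\II$.
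\end{lem}

\begin{proof}
Let $\rho:G\to\II$ be an epimorphism and let $M=\rho^{-1}(\pm1)$. The group $\II$ is perfect and all automorphisms of $A_5$ lift to it. Hence the summands of $f_M$ correspond bijectively to the twists $\sigma\rho$, where $\sigma:G\to\{\pm1\}$ is a homomorphism. Under (I) there are at most two of them. If there are two, some $g\in G$ has components $(1,-1)$, and then $1\pm g$ have components $(2,0)$ and $(0,2)$. With Lemma~\ref{lemLink}, this proves the second statement.

Suppose that $G$ has SFC and that four such homomorphisms $\sigma_1,\ldots,\sigma_4$ form a group. Let $O=\zz_2[(1+\sqrt5)/2]$. Through the four twists, $\zz_2[G]$ maps into $M_2(R)$, where $R\subseteq O^4$ is the ring spanned over $O$ by the vectors $(\sigma_i(g))_i$. The coordinates of an element of $R$ are congruent modulo $2$, and their sum lies in $4O$. Take $s=(1+2E_{12},1,1,1)\in\SL_2(O)^4$. Since $S=WP$, we have $ws=zu$ with $w\in\II^4$, $z\in(O^\times)^4$ and $u\in\GL_2(R)$. Reducing modulo $2$ and using $\II/\{\pm1\}\simeq\SL_2(\ff_4)$, we see that the coordinates of $w$ agree up to sign. So we may change $z$ and $u$ to obtain $s=zu$. The $(1,1)$-entry shows that $z^{-1}\in R$, whence $z\in R$. The $(1,2)$-entry now gives $(2,0,0,0)\in R$, a contradiction.
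\end{proof}

\subsection{Main results}

Corollary~\ref{corQ} and Lemmas~\ref{lemT}, \ref{lemO}, \ref{lemI} show that SFC implies (Q), (T), (O) and (I). By the same lemmas, the last three conditions imply DD. By Proposition~\ref{propSuff}, (Q) and DD imply PC, which in turn implies SFC. This proves both of the following theorems.

\begin{thmA}\label{thmA}
For a finite group $G$ the following are equivalent\textup{:}
\begin{enumerate}
\item[(i)] $\zz[G]$ has projective cancellation\textup{;}
\item[(ii)] $\zz[G]$ has stably free cancellation\textup{;}
\item[(iii)] $G$ satisfies \textup{(Q)} and has the definite decomposition property.
\end{enumerate}
\end{thmA}

\begin{thmA}\label{thmB}
Let $G$ be a finite group. Then $\zz[G]$ has projective cancellation, or equivalently stably free cancellation, if and only if all of the following hold.
\begin{enumerate}
\item[(Q)] At most one normal subgroup of $G$ has a generalized quaternion quotient, and this quotient is $Q_8$, $Q_{12}$, $Q_{16}$ or $Q_{20}$.
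\item[(T)] For each normal subgroup $M$ of index $3$, with $\rho_1,\ldots,\rho_r:G\to\TT$ as in Subsection~\textup{4.1}, every $\zz[\omega]$-linear relation modulo $4$ between the functions $\beta\circ\rho_i$ on $M$ has all its coefficients divisible by $2$.
\item[(O)] For each $M\trianglelefteq G$ with $G/M\simeq\Sigma_3$, with $Z_1,\ldots,Z_r$ as in Subsection~\textup{4.2}, the subgroup $Z_1\cap\cdots\cap Z_r$ has index $4^r$ in $M$ \textup{(}there is no condition if $r=0$\textup{)}.
\item[(I)] $G$ does not map onto $\II\times C_2\times C_2$.
\end{enumerate}
\end{thmA}

Condition (iii) of Theorem~\ref{thmA} only involves the image of $G$ in $\qq[G]f$. So the lifting theorems of \cite{Nic1,Nic2} hold for cancellation without any hypothesis on the units or the $K$-theory of the quotient.

\begin{cor}
Let $N\trianglelefteq G$ be such that every binary polyhedral quotient of $G$ factors through $G/N$. Then $G$ has \textup{PC} if and only if $G/N$ has \textup{PC}.
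\end{cor}

\section{Concluding Remark}

Apart from the groups $Q_{4n}$, the minimal obstructions recalled in Section~\ref{secPre} form a finite list. No finite list suffices once exceptional quotients are allowed.

\begin{prop}
There are infinitely many finite groups without quaternion quotients that fail \textup{SFC} while all their proper quotients have \textup{PC}.
\end{prop}

\begin{proof}
Let $n\geq3$, and let $C\subseteq\ff_2^n$ be the space of vectors of even weight. Regard $(V\otimes C)\rtimes\Sigma_3$ as a subgroup of $\Sigma_4^n$, and let $G$ be its preimage in $\OO^n$. Put $M=O_2(G)$. The commutator map of $M$ takes values in $\{\pm1\}^n\simeq\ff_2^n$. It is the symplectic form of $V$ tensored with the coordinatewise product on $C$. These products span $\ff_2^n$, so $M'=\{\pm1\}^n$ and $|G/G'|=2$. As $G$ is solvable, all its binary polyhedral quotients are therefore isomorphic to $\OO$.

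Let $\rho:G\to\OO$ be an epimorphism. Then $\rho(M)=Q_8$, and on $M'$ the map $\rho$ is the product of the coordinates in some nonempty set $X$. The commutator form of $Q_8$ has rank $2$, so the form $\sum_{i\in X}c_ic_i'$ has rank one on $C$. Its rank is $|X|$ if $|X|<n$, and it is alternating if $|X|=n$. Hence $X=\{i\}$. Comparing radicals, we see that $\rho$ and the $i$-th projection define the same quotient $\Sigma_4$. So, up to an automorphism of $\OO$, they differ by a homomorphism $G\to\{\pm1\}$. This homomorphism is trivial on $M$, and thus they have the same kernel.

The $n$ projections therefore give all binary polyhedral quotients of $G$, and (O) fails. A proper quotient of $G$ retains at most $n-1$ of them. Since $C$ projects onto any $n-1$ coordinates, it satisfies all the conditions of Theorem~\ref{thmB}.
\end{proof}

Under (Q), the proof of Proposition~\ref{propCrit} reduces the study of stably free modules of rank one to the finite set $W\backslash S/P$. We have only decided when this set is a single point.

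\begin{prob}
For the groups satisfying (Q), determine the number of isomorphism classes of stably free $\zz[G]$-modules of rank one.
\end{prob}

\end{document}
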